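\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Fp}{\mathbb F_p}
\newcommand{\Qp}{\mathbb Q_p}
\newcommand{\Zp}{\mathbb Z_p}
\newcommand{\GG}{\mathbf G}
\newcommand{\Gder}{\mathbf G^{\mathrm{der}}}
\newcommand{\frakg}{\mathfrak g}
\newcommand{\fraka}{\mathfrak a}
\newcommand{\fraku}{\mathfrak u}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cU}{\mathcal U}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\Sha}{\operatorname{Sha}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ad}{\operatorname{ad}}
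\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\GL}{\operatorname{GL}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\setlist[enumerate]{label=\textup{(\arabic*)}}

\title[The inverse Galois problem for pro-$p$ subgroups]{The inverse Galois problem for pro-$p$ subgroups of reductive groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $p$ be an odd prime and let $\GG/\Qp$ be a connected reductive group with no anisotropic simple factor. We determine exactly which open pro-$p$ subgroups $U$ of $\GG(\Qp)$ are Galois groups over $\Q$. They are those which become procyclic modulo their quasi-unipotent elements, and each of them is the Galois group of an extension ramified at only finitely many primes. In particular this holds for every principal congruence subgroup of $\SL_n(\Zp)$ or $\GL_n(\Zp)$.

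The classification follows from a local--global principle, over any number field not containing $\mu_p$, for embedding problems with $p$-adic analytic kernel. The proof combines a new finite-level theorem on $p$-extensions with prescribed inertia, obtained from Ramsey's theorem, with a relative lifting argument which allows trivial residual image.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Let $p$ be an odd prime. The $p$-adic inverse Galois problem asks which compact $p$-adic Lie groups are Galois groups over $\Q$, and which of them are Galois groups of finitely ramified extensions. The basic examples are the compact open subgroups of $\GG(\Qp)$ for a reductive group $\GG$. By the theorem of Scholz and Reichardt every finite $p$-group is a Galois group over $\Q$, so it is natural to begin with pro-$p$ subgroups. Here the answer cannot always be positive, as the group $\Zp^2$ shows.

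Much recent work treats the problem up to commensurability, asking only that the image be open. Greenberg \cite{Greenberg} constructed representations with open image in $\GL_n(\Zp)$ for large regular primes $p$. Cornut--Ray \cite{CR}, Maire \cite{Maire} and Tang \cite{Tang} extended this to other groups and primes, and Lim--Maire \cite{LM} to other classes of complex conjugation. Ray \cite{Ray} has recently shown that, for every odd $p$ and $n>1$, some open subgroup of $\GL_n(\Zp)$ is the Galois group of an extension ramified only at $p$. He proves the same for many other split groups. These constructions do not allow an arbitrary image to be named in advance. They also start from a nontrivial complex conjugation, or from a large residual image, and neither is available when the image is a pro-$p$ group.

Two lines of work do control the image. Hajir, Larsen, Maire and Ramakrishna \cite{HLMR} realize every \emph{stably inertially generated} pro-$p$ group, for instance $\ker(\SL_n(\Zp)\to\SL_n(\Z/p^k))$, by a tamely ramified extension. Their construction allows a new prime to ramify at each of infinitely many steps. On the other hand, the lifting method of Ramakrishna \cite{Ram}, in the relative form due to Fakhruddin--Khare--Patrikis \cite{FKP1,FKP2}, gives finitely ramified lifts with large image; see also \cite{NP} for lifts of representations modulo $p^n$. The theorems of \cite{FKP1,FKP2} require $p$ to be large and exclude the trivial residual representation.

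In this paper we give a necessary and sufficient condition, and show that finitely many ramified primes always suffice. Call a connected reductive group $\GG/\Qp$ \emph{isotropic} if every $\Qp$-simple factor of its adjoint group is isotropic. Split and quasi-split groups are examples. An element of $\GG(\Qp)$ is \emph{quasi-unipotent} if some positive power of it is unipotent. For a compact subgroup $U$, let $U^+$ be the closed normal subgroup generated by the quasi-unipotent elements of $U$.

\begin{theorem}\label{thm:main}
Let $p$ be odd, let $\GG/\Qp$ be isotropic, and let $U$ be an open pro-$p$ subgroup of $\GG(\Qp)$. Let $F$ be a number field with $\mu_p\not\subset F_v$ for all $v\mid p$. The following are equivalent.
\begin{enumerate}
\item $U$ is a Galois group over $F$.
\item $U$ is the Galois group of a finitely ramified extension of $F$.
\item $U/U^+$ is the Galois group of an extension of $F$ unramified outside $p$.
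\end{enumerate}
For $F=\Q$, they hold if and only if $U/U^+$ is procyclic.
\end{theorem}

The group $U/U^+$ is virtually abelian, and it is finite when $\GG$ is semisimple. Thus the whole problem reduces to a question about a much smaller group, with ramification at the one prime $p$. Theorem \ref{thm:main} is a case of the following local--global principle, in which $U$ need not be pro-$p$. Put $\frakg=\Lie(\Gder)$.

\begin{theorem}\label{thm:hasse}
Let $p$ be odd, let $\GG/\Qp$ be isotropic, and let $U\subset\GG(\Qp)$ be a compact subgroup. Let $P$ be a closed normal pro-$p$ subgroup of $U$ with $P=P^+$, containing an open subgroup of $\Gder(\Qp)$. Let $F$ be a number field and $\bar\rho:G_F\to U/P$ a continuous surjection, cutting out a field $K$ with $\mu_p\not\subset K$. Let $S$ be a finite set of places containing those above $p\infty$ and those ramified in $K$.

Suppose that $\bar\rho|_{G_v}$ has a lift $r_v:G_v\to U$ for each $v\in S$, and that $H^2(F_v,\Ad r_v(\frakg))=0$ for $v\mid p$. Then $\bar\rho$ lifts to a finitely ramified \emph{surjection} $\rho:G_F\to U$. Moreover $\rho|_{G_v}$ can be taken, up to conjugation by $P$, arbitrarily close to $r_v$ for all $v\in S$.

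The condition on $H^2$ at $v\mid p$ is automatic if the completions of $K$ above $v$ do not contain $\mu_p$.
\end{theorem}

We record some consequences over $\Q$.

\begin{corollary}\label{cor:main}
Let $p$ be any odd prime.
\begin{enumerate}
\item Let $\GG$ be $\GL_n$ or a split simply connected semisimple group over $\Zp$. For every $k\geq1$, the kernel of $\GG(\Zp)\to\GG(\Z/p^k)$ is the Galois group of a finitely ramified extension of $\Q$.
\item Let $\GG$ be split, simply connected and semisimple over $\Zp$. The same conclusion holds for the Iwahori and pro-$p$ Iwahori subgroups. Every $\GG(\Fp)$-extension of $\Q$ which is unramified at $p$, with ramification indices prime to $p$, lies in a finitely ramified $\GG(\Zp)$-extension.
\item Let $\GG/\Qp$ be isotropic and let $\iota\in\GG(\Qp)$ satisfy $\iota^2=1$. There is a finitely ramified representation $G_\Q\to\GG(\Qp)$ with open image sending complex conjugation to $\iota$ if and only if $\dim Z(\GG)\leq1$.
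\end{enumerate}
\end{corollary}

Part (1) gives finitely ramified realizations of the groups $\ker(\SL_n(\Zp)\to\SL_n(\Z/p^k))$ of \cite{HLMR}, now with ramification allowed at $p$. Part (3) removes the assumptions that $\GG$ be split and $p$ large from \cite[Theorem 1.1]{Tang}. It includes totally real representations with open image in $\SL_2(\Zp)$ for all odd $p$. Auxiliary ramified primes cannot be avoided in Theorem \ref{thm:main}, since a pro-$p$ extension of $\Q$ unramified outside $p$ is abelian. We make no attempt to minimize their number, and we do not treat $p=2$.

The proof has three steps. Tame inertia must map to quasi-unipotent elements, and the successive layers of $U$ need not contain any. So the methods of Scholz--Reichardt and Neukirch \cite{Neukirch}, which introduce inertia in each layer in turn, do not apply. In Section \ref{sec:finite} we solve finite embedding problems using only prescribed inertia elements. The argument extends the doubling trick of Khare--Larsen--Ramakrishna \cite{KLR} from one abelian layer to all nilpotent layers at once, with Ramsey's theorem in place of the pigeonhole principle. In Sections \ref{sec:local} and \ref{sec:aux} we take a solution at a very high level and add primes of Ramakrishna type until the dual Selmer group modulo $p^m$ is killed by $p^{m-1}$. The essential point is that $m$ is independent of the level and of the number of primes already used. In Section \ref{sec:proof} we lift to characteristic zero with a window of fixed width, as in \cite{FKP1} and \cite{Ray}.

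\section{Preliminaries}\label{sec:prelim}

All homomorphisms and cochains are continuous, and generation is topological.

For each place $v$ of $F$ we choose a decomposition group $G_v\subset G_F$. For finite $v\nmid p$ of norm $q_v$, the tame quotient of $G_v$ has the profinite presentation $\langle\sigma_v,\tau_v\mid\sigma_v\tau_v\sigma_v^{-1}=\tau_v^{q_v}\rangle$. We write $\chi$ for the $p$-adic cyclotomic character. For a finite $p$-primary $G_F$-module $A$ put $A^*=\Hom(A,\mu_{p^\infty})$. We fix a generator of $\Zp(1)$, so that all pairings take values in $\Qp/\Zp$. Suppose that $A$ and $\eta\in H^1(F_v,A^*)$ are unramified at $v\nmid p$. For a suitable normalization of $\tau_v$, the local Tate pairing is
\begin{equation}\label{eq:pairing}
\langle f,\eta\rangle_v=\langle f(\tau_v),\eta(\sigma_v)\rangle .
\end{equation}

Let $\cL_v\subset H^1(F_v,A)$ be subgroups, equal to the unramified classes for almost all $v$. Poitou--Tate duality \cite[\S8.6]{NSW} gives $\Sha^2(F,A)\simeq\Sha^1(F,A^*)^\vee$ and an exact sequence
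\begin{equation}\label{eq:PT}
H^1(F,A)\to\bigoplus_vH^1(F_v,A)/\cL_v\to H^1_{\cL^\perp}(F,A^*)^\vee\to\Sha^1(F,A^*)^\vee\to0 .
\end{equation}
The Greenberg--Wiles formula \cite[Theorem 8.7.9]{NSW} reads
\begin{equation}\label{eq:GW}
\frac{|H^1_\cL(F,A)|}{|H^1_{\cL^\perp}(F,A^*)|}=\frac{|H^0(F,A)|}{|H^0(F,A^*)|}\prod_v\frac{|\cL_v|}{|H^0(F_v,A)|}.
\end{equation}
The obstruction to an embedding problem with kernel $A$ lies in $H^2$, and two solutions differ by a cocycle \cite[\S3.5]{NSW}.

\begin{lemma}\label{lem:vanish}
Let $K/F$ be finite Galois with $\mu_p\not\subset K$. Let $K_1/K$ be a finite $p$-extension, Galois over $F$, such that $G_{K_1}$ acts trivially on $A$. Put $K'=K_1(\mu_{p^b})$, where $1\leq b\leq\infty$ and $p^bA=0$. Then $H^j(K'/F,A^*)=0$ for all $j$. Consequently $\Sha^1(F,A^*)=0$, and a locally solvable embedding problem with kernel $A$ is solvable.
\end{lemma}

\begin{proof}
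Since $\mu_p\not\subset K_1$, the prime-to-$p$ part of $\Gal(K'/K_1)$ is nontrivial. It is normal in $\Gal(K'/F)$ and acts on $A^*$ by a nontrivial character, so all cohomology vanishes. By Chebotarev's theorem, $\Sha^1(F,A^*)\subset H^1(K'/F,A^*)$.
\end{proof}

We shall use the following form of Frattini's argument. Let $\Pi$ be a normal $p$-subgroup of a finite group $\Gamma$, normally generated by a set $\Theta$. A subgroup which maps onto $\Gamma/\Pi$ and contains a $\Pi$-conjugate of each element of $\Theta$ is all of $\Gamma$.

From now until the deduction of Theorem \ref{thm:hasse} in Section \ref{sec:proof}, we work in the following setting.

\begin{quote}
$U$ is a compact $p$-adic Lie group with semisimple Lie algebra $\frakg$, and every simple ideal of $\frakg$ contains a nonzero nilpotent element. The subgroup $P$ is open, normal and pro-$p$, and is generated by elements $\theta_1,\dots,\theta_r$ with nilpotent logarithms.
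\end{quote}

The $U$-submodules of $\frakg$ are ideals. Hence $\frakg=\bigoplus_i\frakg_i$ with $\frakg_i$ irreducible and pairwise non-isomorphic. The algebra $E=\End_U(\frakg)$ lies in the centroid of $\frakg$, so it is a product of fields $E_i=\End_U(\frakg_i)$. Let $\cO=\prod\cO_i$ be its maximal order. Fix a lattice $L=\bigoplus L_i$ in $\frakg$, stable under $U$ and $\cO$, and so small that $[L,L]\subset p^2L$ and $\exp(L)$ is a uniform subgroup of $P$; see \cite[Chapter 9]{DDMS}. The groups $U_n=\exp(p^nL)$ are normal in $U$, and $U_n$ acts trivially on $L/p^n$. The Campbell--Hausdorff formula gives
\begin{equation}\label{eq:BCH}
\exp(x)\exp(y)\equiv\exp(x+y)\pmod{U_{a+b}}\qquad(x\in p^aL,\ y\in p^bL).
\end{equation}
In particular $x\mapsto\exp(p^nx)$ identifies $L/p^m$ with $U_n/U_{n+m}$ for $n\geq m$. Note that $U_1$ lies in the Frattini subgroups of $P$ and of $U$.

\begin{lemma}\label{lem:theta}
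Suppose that $\theta\in P$ has nilpotent logarithm $X$. There is $H_\theta\in\frakg$ such that conjugation by $\exp(\log q\cdot H_\theta)$ sends $\theta$ to $\theta^q$, for all $q\in\Zp$ sufficiently close to $1$.
\end{lemma}

\begin{proof}
The automorphism $\Ad(\theta)\exp(-\ad X)$ has finite order and fixes $X$. By the Jacobson--Morozov theorem and averaging, it fixes some $H$ with $[H,X]=X$. Then $\Ad(\theta)H=H-X$. For small $t$ we get
\[
\exp(tH)\,\theta\exp(-tH)\,\theta^{-1}=\exp(tH)\exp(-t(H-X))=\exp((e^t-1)X)=\theta^{e^t-1}.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:H}
For each $i$ there is a semisimple element $H_i\in\frakg$ with the following properties. The space $W_i=\ker(\ad H_i-1)$ is nonzero and lies in $\frakg_i$. If $\fraka_i$ is the common centralizer of $H_i$ and $W_i$, then $\fraka_i+[H_i,\frakg]$ has codimension $\dim W_i$ in $\frakg$.
\end{lemma}

\begin{proof}
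Choose an $\mathfrak{sl}_2$-triple $(X,H,Y)$ in $\frakg_i$, and let $\frakg(j)$ be the $j$-eigenspace of $\ad H$. Let $\fraka$ be a Cartan subalgebra of the reductive centralizer of the triple, and let $\mathfrak m$ be the centralizer of $\fraka$ in $\frakg$. Put $H_i=H/2+Z$ with $Z\in\fraka$ generic. Then $\ker\ad H_i=\mathfrak m\cap\frakg(0)$ and $W_i=\mathfrak m\cap\frakg(2)$. By $\mathfrak{sl}_2$-theory, $\ad X$ maps the first space onto the second, with kernel $\fraka$. As $X\in W_i$ and $\fraka$ centralizes $\mathfrak m$, we have $\fraka_i=\fraka$. The claim follows from $\frakg=\ker\ad H_i\oplus[H_i,\frakg]$.
\end{proof}

These subspaces are all $E$-stable. The space $\fraka_i+[H_i,\frakg]$ contains $W_i$ and every $\frakg_j$ with $j\neq i$. Put $k_i=\dim_{E_i}W_i$. Choose an $\cO_i$-basis $e_1,\dots,e_{k_i}$ of $W_i\cap L$, and an $\cO_i$-linear surjection
\[
\alpha_i:L_i\longrightarrow\cO_i^{k_i}\qquad\text{with kernel }L_i\cap(\fraka_i+[H_i,\frakg]).
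\]

\section{Finite-level embedding problems with prescribed inertia}\label{sec:finite}

This section concerns only finite groups.

\begin{theorem}\label{thm:finite}
Let $\Gamma$ be a finite group and $\Pi$ a normal $p$-subgroup, normally generated by $\theta_1,\dots,\theta_r$. Let $\bar\varphi:G_F\to\Gamma/\Pi$ be a surjection whose field $K$ does not contain $\mu_p$. Let $S$ be a finite set of places containing those above $p\infty$ and those ramified in $K$. For $v\in S$ let $\varphi_v:G_v\to\Gamma$ lift $\bar\varphi|_{G_v}$. Let $b\geq1$ satisfy $p^b\geq|\Pi|$.

Then there are a surjective lift $\varphi:G_F\to\Gamma$ of $\bar\varphi$ and disjoint nonempty finite sets $Q_1,\dots,Q_r$ of primes outside $S$ such that:
\begin{enumerate}
\item $\varphi$ is unramified outside $S\cup Q_1\cup\dots\cup Q_r$;
\item for $v\in S$, the restriction $\varphi|_{G_v}$ is $\Pi$-conjugate to $\varphi_v$;
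\item for $v\in Q_j$ one has $q_v\equiv1\pmod{p^b}$, and $\varphi|_{G_v}$ is $\Pi$-conjugate to the tame homomorphism $(\sigma_v,\tau_v)\mapsto(1,\theta_j)$, for suitable $\sigma_v,\tau_v$.
\end{enumerate}
\end{theorem}

It suffices to treat $r=1$. Indeed, filter $\Pi$ by the normal closures of $\{\theta_j,\dots,\theta_r\}$ and solve the resulting problems in turn. At each stage add the new primes to $S$, with the local lifts in (3), conjugated as necessary. The field $K$ grows by $p$-extensions and so never contains $\mu_p$. We therefore assume that $\Pi$ is the normal closure of one element $\theta$.

There are finitely many simple $\Fp[\Gamma/\Pi]$-modules $Z$. By Lemma \ref{lem:vanish} and Chebotarev's theorem, we can fix a finite set $T$ of primes outside $S$, split completely in $K(\mu_p)$, such that for all these $Z$ the map
\begin{equation}\label{eq:T}
H^1(G_{F,S},Z^*)\longrightarrow\bigoplus_{v\in T}H^1(F_v,Z^*)\quad\text{is injective.}
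\end{equation}

Let $\cE$ be a finite group with a surjection to $\Gamma/\Pi$ whose kernel $\cE^0$ is a $p$-group. Let $Q$ be a finite set of primes outside $S\cup T$, split completely in $K(\mu_{p^b})$. A \emph{$Q$-marking} of $\cE$ consists of lifts $\psi_v:G_v\to\cE$ of $\bar\varphi|_{G_v}$ for $v\in S$, and elements $x_v,y_v\in\cE^0$ for $v\in T\cup Q$. Let $\cE^\flat$ be the quotient of $\cE$ by the relators
\[
y_vx_vy_v^{-1}x_v^{-q_v}\qquad(v\in T\cup Q).
\]
We say that the marking is \emph{realized} by a lift $\psi:G_F\to\cE^\flat$ of $\bar\varphi$ if $\psi$ is unramified outside $S\cup T\cup Q$ and, up to conjugation by $\cE^0$, restricts to $\psi_v$ at $v\in S$ and to $(\sigma_v,\tau_v)\mapsto(y_v,x_v)$ at $v\in T\cup Q$.

The next two lemmas are complementary. The first lifts a realized marking through any $p$-group, with no control on some of the entries. The second controls an abelian layer at the cost of one new prime.

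\begin{lemma}\label{lem:free}
Let $\cE'\to\cE$ be a surjection whose kernel is a $p$-group, and let $\cE$ carry a realized $Q$-marking. Any lifts to $\cE'$ of the $\psi_v$ for $v\in S$ and of the $x_v$ for $v\in Q$ extend to a realized $Q$-marking of $\cE'$ which lifts the given one.
\end{lemma}

\begin{proof}
We may assume that the kernel $Z$ is a minimal normal subgroup. It is then central in $\cE'^0$ and is a simple $\Fp[\Gamma/\Pi]$-module. Lift the remaining entries arbitrarily. Since $q_v\equiv1\pmod p$, the relators do not depend on these lifts. The kernel of $\cE'^\flat\to\cE^\flat$ is either trivial, in which case we are done, or $Z$.

In the second case, the marking gives local lifts of $\psi$ at $S\cup T\cup Q$, and there are unramified lifts elsewhere. Lemma \ref{lem:vanish} gives a global lift. Apply \eqref{eq:PT} with $\cL_v=0$ on $S$, with $\cL_v=H^1(F_v,Z)$ on $T$, and with the unramified condition elsewhere. The dual Selmer group vanishes by \eqref{eq:T}. So we can twist the global lift until it agrees with the local ones up to conjugation on $S$, and up to an unramified cocycle outside $S\cup T$. At $v\in T\cup Q$ the remaining difference is a homomorphism $G_v\to Z$, unramified if $v\in Q$. We absorb it into $y_v$ and, for $v\in T$, into $x_v$.
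\end{proof}

\begin{lemma}\label{lem:control}
Let $\cE'\to\cE$ be a surjection with abelian kernel $A$ killed by $p^b$. Let $\cE'$ carry a $Q$-marking whose image in $\cE$ is realized by $\psi$. Suppose that $x\in A$ generates the image of $A$ in $\cE'^\flat$ as a $G_F$-module. Suppose that the image of $y\in\cE^0$ in $\cE^\flat$ lies in $\psi(G_{K(\mu_{p^b})})$. Then there are a prime $u$ and a lift $y'\in\cE'$ of $y$ such that adjoining $(x_u,y_u)=(x,y')$ gives a realized $Q\cup\{u\}$-marking of $\cE'$.
\end{lemma}

\begin{proof}
For $q_u\equiv1\pmod{p^b}$ the new relator is $y'xy'^{-1}x^{-1}$, which depends neither on $u$ nor on the lift $y'$. Let $\cE''$ be the quotient of $\cE'^\flat$ by it, and let $\bar A$ be the kernel of $\cE''\to\cE^\flat$. The module $\bar A$ is generated by $x$, and $y$ fixes $x$.

As before, $\psi$ has a global lift $\psi'$ to $\cE''$. Let $\Sigma\supset S\cup T\cup Q$ be a finite set containing its ramification. For $v\in\Sigma$ let $z_v\in H^1(F_v,\bar A)$ be the class which twists $\psi'|_{G_v}$ into the marked local lift, or into an unramified lift if $v\notin S\cup T\cup Q$.

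Put $B=H^1(G_{F,\Sigma},\bar A^*)$, and let $K'$ be the field cut out by $\psi$ with $\mu_{p^b}$ adjoined. If $0\neq\eta\in B$, then $\eta(G_{K'})$ is a nonzero submodule of $\bar A^*$ by Lemma \ref{lem:vanish}. It is therefore not orthogonal to $x$. Hence the homomorphism
\[
G_{K'}\longrightarrow B^\vee,\qquad h\longmapsto\bigl(\eta\mapsto\langle x,\eta(h)\rangle\bigr)
\]
is surjective. Choose $\gamma\in G_{K(\mu_{p^b})}$ with $\psi(\gamma)=y$, and then $h\in G_{K'}$ such that
\[
\langle x,\eta(h\gamma)\rangle+\sum_{v\in\Sigma}\langle z_v,\eta\rangle_v=0\qquad\text{for all }\eta\in B.
\]
Let $u\notin\Sigma$ be a prime with Frobenius $h\gamma$ in the finite extension of $K'$ cut out by $B$. Since $\sigma_u$ fixes $x$ and $q_u\equiv 1\pmod{p^b}$, there is a local class at $u$ with value $x$ on $\tau_u$. By \eqref{eq:pairing} and \eqref{eq:PT}, there is a global class $f$, unramified outside $\Sigma\cup\{u\}$, with $f|_{G_v}=z_v$ on $\Sigma$ and $f(\tau_u)=x$. The twist of $\psi'$ by $f$ sends $\tau_u$ to $x$, and $\sigma_u$ to the image of some lift $y'$ of $y$.
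\end{proof}

We apply these lemmas to the cube groups of Host and Kra \cite{HK}, whose construction we recall. Put $\Pi_0=\Gamma$, $\Pi_1=\Pi$ and $\Pi_{s+1}=[\Pi_s,\Pi]$ for $s\geq1$. Then $[\Pi_s,\Pi_t]\subset\Pi_{s+t}$. Let $Q$ be a finite ordered set. Order its subsets by declaring $J<J'$ if the largest element of the symmetric difference lies in $J'$. This order refines inclusion.

For $g\in\Gamma$ and $J\subset Q$, let $g^{[J]}$ be the function on subsets $I\subset Q$ equal to $g$ if $I\supset J$ and to $1$ otherwise. Every $\Gamma$-valued function $f$ on the subsets of $Q$ factors uniquely as an increasing product $\prod_J\beta_J(f)^{[J]}$. That is,
\begin{equation}\label{eq:cube}
f(I)=\prod_{J\subset I}\beta_J(f).
\end{equation}
The coordinate $\beta_J(f)$ depends only on the values of $f$ on subsets of $J$. Define
\[
\cE(Q)=\{f:\beta_J(f)\in\Pi_{|J|}\text{ for all }J\},\qquad
\cE^+(Q)=\{f:\beta_J(f)\in\Pi_{|J|+1}\text{ for all }J\}.
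\]

\begin{lemma}\label{lem:cube}
Under pointwise multiplication, $\cE(Q)$ is a group and $\cE^+(Q)$ is a normal subgroup. The cosets of $\cE^+(Q)$ are parametrized by the classes $\beta_J\bmod\Pi_{|J|+1}$. The quotient is generated by the constant functions and the elements $\theta^{[v]}$, $v\in Q$.
\end{lemma}

\begin{proof}
We have $[g^{[J]},h^{[J']}]=[g,h]^{[J\cup J']}$. By descending induction on $J_0$, the elements of either set with $\beta_J=1$ for $J<J_0$ form a subgroup normalized by every $g^{[J]}$ with $g\in\Pi_{|J|}$. This proves the first claim. By normality, $\prod_J\Pi_{|J|}/\Pi_{|J|+1}$ maps onto the quotient, and the two sets have the same size. Finally, for $s\geq1$ the group $\Pi_s/\Pi_{s+1}$ is generated by $s$-fold commutators of conjugates of $\theta$. The commutator formula then gives the last claim.
\end{proof}

All values of an element of $\cE(Q)$ are congruent modulo $\Pi$. This defines a surjection $\cE(Q)\to\Gamma/\Pi$ whose kernel is a $p$-group. When $Q$ is a set of primes, call a $Q$-marking of $\cE(Q)$ \emph{standard} if $\psi_v$ is $\varphi_v$, viewed as taking values in the constant functions, for $v\in S$, and $x_v=\theta^{[v]}$ for $v\in Q$. Lemma \ref{lem:free}, applied to $\Gamma\to\Gamma/\Pi$, gives a realized standard marking of $\cE(\emptyset)=\Gamma$.

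\begin{proposition}\label{prop:extend}
Given a realized standard marking of $\cE(Q)$, there are a prime $u$, placed last in the ordering, and a realized standard marking of $\cE(Q\cup\{u\})$ whose old entries restrict to the given ones. The following coordinates can be prescribed arbitrarily in $\Pi_{|J|}/\Pi_{|J|+1}$:
\begin{enumerate}
\item $\beta_J(x_v)$ for $v\in T$ and $\beta_J(y_v)$ for $v\in Q$, whenever $u\in J$;
\item $\beta_J(y_u)$, whenever $\emptyset\neq J\subset Q$.
\end{enumerate}
\end{proposition}

\begin{proof}
Treat $u$ for the moment as a symbol. Let $\cN$ be the kernel of restriction from $\cE(Q\cup\{u\})$ to $\cE=\cE(Q)$. Put $\cN^+=\cN\cap\cE^+(Q\cup\{u\})$ and $\cE'=\cE(Q\cup\{u\})/\cN^+$. The kernel of $\cE'\to\cE$ is
\[
A=\cN/\cN^+\simeq\prod_{J\ni u}\Pi_{|J|}/\Pi_{|J|+1}.
\]
It is abelian, because $|J\cup J'|<|J|+|J'|$ when $u\in J\cap J'$. It is killed by $p^b$, and $\cE^+(Q)$ acts trivially on it. By Lemma \ref{lem:cube}, it is generated as an $\cE$-module by $x=\theta^{[u]}$.

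Let $\psi$ realize the marking, and let $\bar\cE$ be the quotient of $\cE^\flat$ by the image of $\cE^+(Q)$. The constants from $\Pi$ lie in $\cE^+(Q)$. Hence the kernel $\bar\cE^0$ of $\bar\cE\to\Gamma/\Pi$ is normally generated by the $x_v$, $v\in Q$. By Frattini's argument, $G_F\to\bar\cE$ is surjective, so $x$ generates the image of $A$ in any marked quotient $\cE'^\flat$ as a $G_F$-module. Moreover, the normal closure of the inertia groups at $Q$ lies in $G_{K(\mu_{p^b})}$ and maps onto $\bar\cE^0$. Every class in $\cE^0/\cE^+(Q)$ therefore has a representative $y$ as in Lemma \ref{lem:control}.

Choose $y$ with the coordinates (2), and lift the old marking to $\cE'$ in the standard way, with the coordinates (1). Apply Lemma \ref{lem:control}, and then Lemma \ref{lem:free} for $\cE(Q\cup\{u\})\to\cE'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:finite}]
Choose $n\geq1$ with $\Pi_n=1$. Using Proposition \ref{prop:extend}, we choose infinitely many primes in rounds. Round $a\geq 1$ consists of primes $v(a,1)<\dots<v(a,n)$, ordered by the time of choice. Once a coordinate $\beta_J(x_v)$ or $\beta_J(y_v)$ is defined, later steps do not change it.

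An \emph{observer} $w$ is either a prime in $T$ or an index in $\{1,\dots,n\}$. Put $o(w)=\emptyset$ in the first case and $o(w)=\{w\}$ in the second. For $J\subset\{1,\dots,n\}$, call $|J\setminus o(w)|$ the \emph{level} of $(w,J)$, and put $k=|J\cup o(w)|$. Given rounds $a_1<\dots<a_k$, replace the $l$-th smallest element $j$ of $J\cup o(w)$ by the prime $v(a_l,j)$. This turns $J$ into a set of primes $\widetilde J$, and turns $w$ into a prime $\widetilde w$ (with $\widetilde w=w$ if $w\in T$). Define
\[
B(w,J;a_1,\dots,a_k)=
\begin{cases}\beta_{\widetilde J}(x_{\widetilde w})&\text{if }w\in T,\\ \beta_{\widetilde J}(y_{\widetilde w})&\text{otherwise.}\end{cases}
\]
This element lies in $\Pi\cap\Pi_{|J|}$. Suppose that $J$ is nonempty and disjoint from $o(w)$. Then we may prescribe it modulo $\Pi_{|J|+1}$ during round $a_k$, and distinct data correspond to distinct coordinates.

We make the prescriptions as follows. For $1\leq s<n$, fix a set $J(w,s)$ of size $s$ disjoint from $o(w)$. Let $|J|=s\geq1$ with $J\cap o(w)=\emptyset$. If $J\neq J(w,s)$, prescribe $1$. If $J=J(w,s)$, form the increasing product
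\[
D=\prod_{J'\text{ of level}<s}B(w,J';a_1,\dots,a_{k'}),\qquad k'=|J'\cup o(w)|.
\]
Since $k'<k$, this product is known before round $a_k$ begins. Prescribe $D^{-1}$ if $D\in\Pi_s$, and $1$ otherwise.

By Ramsey's theorem, there is an infinite set of rounds on which each of the finitely many functions $B(w,J;\cdot)$ is constant, say equal to $B(w,J)$. Let $D_s(w)$ be the increasing product of the $B(w,J)$ of level less than $s$. We claim that $D_s(w)\in\Pi_s$ for $1\leq s\leq n$. This is clear for $s=1$. The factors of level $s$ are central in $\Pi/\Pi_{s+1}$, and those for which $J$ meets $o(w)$ lie in $\Pi_{s+1}$. So if $s<n$ and $D_s(w)\in\Pi_s$, our prescriptions give
\[
D_{s+1}(w)\equiv D_s(w)\,B(w,J(w,s))\equiv1\pmod{\Pi_{s+1}}.
\]
The claim follows. Factors of level at least $n$ are trivial, so $\prod_JB(w,J)=1$ for every observer $w$.

Take rounds $a_1<\dots<a_n$ in the homogeneous set, and put $I=\{v(a_j,j):1\leq j\leq n\}$. Let $Q$ be an initial segment of our primes containing $I$, and let $\varepsilon:\cE(Q)\to\Gamma$ be evaluation at $I$. By \eqref{eq:cube},
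\[
\varepsilon(x_v)=1\quad\bigl(v\in T\cup(Q\setminus I)\bigr),\qquad
\bigl(\varepsilon(y_v),\varepsilon(x_v)\bigr)=(1,\theta)\quad(v\in I).
\]
Thus $\varepsilon$ kills all the relators. If $\psi$ realizes the marking, then $\varphi=\varepsilon\circ\psi$ satisfies (1)--(3) with $Q_1=I$. It is surjective by Frattini's argument.
\end{proof}

\section{Local deformation conditions}\label{sec:local}

Return to the setting of Section \ref{sec:prelim}. Fix $m\geq2$, and put $M=L/p^m=\bigoplus M_i$ and $d_i=\dim_{\Qp}\frakg_i$. A \emph{local condition} at $v$ with \emph{threshold} $n_0\geq m$ is a pair $(\cD_v,Z_v)$ such that:
\begin{itemize}
\item $\cD_v$ is a nonempty set of homomorphisms $G_v\to U$, all congruent modulo $U_m$;
\item $Z_v=\bigoplus Z_{v,i}\subset Z^1(G_v,M)$ is an $\cO$-submodule, free over $\Z/p^m$, which contains the coboundaries;
\item for $r\in\cD_v$, $z\in Z_v$ and $n\geq n_0$, there is $r'\in\cD_v$ with $r'\equiv\exp(p^nz)\,r\pmod{U_{n+m}}$.
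\end{itemize}
Conjugating a local condition by an element of $U$ preserves its threshold. We need thresholds which do not depend on the prime.

Let $a=(a_1,\dots,a_l)\in U^l$, and let $\fraku_1,\dots,\fraku_l$ be $E$-subspaces of $\frakg$. Put
\[
\cZ=L^l\cap\bigl\{\bigl((1-\Ad a_j)w+u_j\bigr)_j:\ w\in\frakg,\ u_j\in\fraku_j\bigr\}.
\]
Choose $e\geq0$ such that every element of $p^e\cZ$ has such an expression with $w$ and all $u_j$ in $L$.

\begin{lemma}\label{lem:chart}
Let $g_1,\dots,g_l$ generate a quotient of $G_v$, and let $a_j'\equiv a_j\pmod{U_{m+e}}$. Suppose that each assignment
\[
g_j\longmapsto g\exp(u_j)a_j'g^{-1}\qquad(g\in U_{m+e},\ u_j\in\fraku_j\cap p^{m+e}L)
\]
defines a homomorphism on this quotient, and let $\cD_v$ be the set of these. Then $\cZ/p^m\cZ$ is identified, by evaluation at the $g_j$, with a module $Z_v$ of cocycles, and $(\cD_v,Z_v)$ is a local condition with threshold $m+2e$.
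\end{lemma}

\begin{proof}
Let $r\in\cD_v$ have parameters $g,u_j$, and let $z\in\cZ$. Write $p^ez_j=(1-\Ad a_j)w+u_j'$ with $w\in L$ and $u_j'\in\fraku_j\cap L$. For $n\geq m+2e$, let $r'$ have parameters $g\exp(p^{n-e}w)$ and $u_j+p^{n-e}u_j'$. Put $b_j=\exp(u_j)a_j'$. By \eqref{eq:BCH}, modulo $U_{n+m}$ we have
\[
r'(g_j)\equiv g\exp\bigl(p^{n-e}(w+u_j'-\Ad(b_j)w)\bigr)b_jg^{-1}\equiv\exp(p^nz_j)\,r(g_j),
\]
because $b_j\equiv a_j\pmod{U_{m+e}}$. Since $r$ and $r'$ are homomorphisms, the $z_j\bmod p^m$ are the values of a cocycle. The lattice $\cZ$ is saturated and $\cO$-stable, and its reduction contains the coboundaries.
\end{proof}

We use the lemma in four cases, always with $v\nmid p$.

\smallskip\noindent
\textbf{(U)} \emph{Unramified primes.} Take $g_1=\sigma_v$, any $a_1=a_1'$, and $\fraku_1=\frakg$. Then $e=0$, and $Z_v$ consists of all unramified cocycles.

\smallskip\noindent
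\textbf{(S)} \emph{A given lift $r_v$.} For finite $v$, let $I$ be the image of inertia under $r_v$. Then $r_v$ factors through the quotient $I\rtimes\widehat\Z$ of $G_v$. Let $g_1$ generate $\widehat\Z$, and let $g_2,\dots,g_l$ generate $I$. Take $a_j=a_j'=r_v(g_j)$, $\fraku_1=\frakg^I$, and $\fraku_j=0$ for $j>1$. The map $(w,u_1)\mapsto((1-\Ad a_j)w+u_j)_j$ on $\frakg\oplus\frakg^I$ has kernel isomorphic to $\frakg^I$. For archimedean $v$, use a generator of $G_v$ and $\fraku_1=0$.

\smallskip\noindent
\textbf{(I)} \emph{Inertia $\theta=\theta_j$, with $q_v$ close to $1$.} Take $(g_1,g_2)=(\sigma_v,\tau_v)$ and
\[
a=(1,\theta),\qquad a'=(\exp(\log q_v\cdot H_\theta),\theta),\qquad \fraku_1=\frakg^\theta,\qquad\fraku_2=0.
\]
The tame relation holds by Lemma \ref{lem:theta}. Here $\cZ\otimes\Qp=\frakg^\theta\times(1-\Ad\theta)\frakg$.

\smallskip\noindent
\textbf{(A)} \emph{Auxiliary primes of type $i$, with parameter $t$.} Here $t\neq0$ is small and $q_v$ is close to $\exp(t)$. Take $(g_1,g_2)=(\sigma_v,\tau_v)$ and
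\[
a=(\exp(tH_i),1),\qquad a'=(\exp(\log q_v\cdot H_i),1),\qquad\fraku_1=\fraka_i,\qquad\fraku_2=W_i.
\]
The tame relation holds because $\exp(u_1)a_1'$ acts on $W_i$ as $q_v$. We have $\cZ\otimes\Qp=(\fraka_i+[H_i,\frakg])\times W_i$. Thus $Z_{v,j}$ is the unramified condition for $j\neq i$, while
\begin{equation}\label{eq:ram}
Z_{v,i}=\{f:\ f(\tau_v)\in(W_i\cap L)/p^m,\ \ \alpha_i(f(\sigma_v))=0\}.
\end{equation}
This is a version of Ramakrishna's condition \cite{Ram} for groups that need not be split.

\smallskip
At every finite $v\nmid p$, in all four cases, each $Z_{v,j}$ has rank $d_j$; in case (A) this is Lemma \ref{lem:H}. The integer $e$ depends only on $\theta$ in case (I), and only on $i$ and $t$ in case (A).

\begin{lemma}\label{lem:atp}
Let $v\mid p$, and let $r_v:G_v\to U$ satisfy $H^2(F_v,\frakg)=0$. There is a local condition with $r_v\in\cD_v$ for which $Z_{v,i}$ has rank $d_i(1+[F_v:\Qp])$.
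\end{lemma}

\begin{proof}
Put $Z_v=Z^1(G_v,L)/p^m$. Its rank is given by the local Euler characteristic formula. Let $p^e$ kill the finite group $H^2(F_v,L)$, and put $m'=m+e$. Since $G_v$ has cohomological dimension two, $p^e$ also kills $H^2(F_v,L/p^{m'})$. Let $\cD_v$ consist of all homomorphisms congruent to $r_v$ modulo $U_{m'}$.

Suppose that $j\geq m'+e$ and that $s:G_v\to U/U_j$ is congruent to $r_v$ modulo $U_{m'}$. The natural map $U_j/U_{j+m'}\to U_{j-e}/U_{j-e+m'}$ is multiplication by $p^e$ on $L/p^{m'}$. It therefore kills the obstruction class of $s$, so $s\bmod U_{j-e}$ lifts to level $j-e+m'>j$. Iterating and passing to the limit, we find an element of $\cD_v$ congruent to $s$ modulo $U_{j-e}$.

Now let $r\in\cD_v$, $z\in Z^1(G_v,L)$ and $n\geq m'$. Then $s=\exp(p^nz)r$ is a homomorphism modulo $U_{n+m'}$. The previous paragraph, with $j=n+m'$, shows that $m'$ is a threshold.
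\end{proof}

\section{The initial lift and the auxiliary primes}\label{sec:aux}

Let $\bar\rho:G_F\to U/P$, $K$, $S$ and the $r_v$ satisfy the hypotheses stated for them in Theorem \ref{thm:hasse}. In our present setting $K/F$ is finite. The order in which the constants are chosen matters, so we fix them first.

Let $\cU\subset U\times\Zp^\times$ be the inverse image of $(\bar\rho,\chi)(G_F)$. It is an open subgroup, and it acts on $L_i$ and on $L_i^*=\Hom(L_i,\Zp(1))$. The associated $\Qp$-representations are irreducible with commutant $E_i$. They are not isomorphic, since $\cU$ contains an element $(1,a)$ with $a\neq1$. By the density theorem, there is $c_1$ such that the $\Zp$-span of $\cU$ contains $p^{c_1}\Lambda_i$ for all $i$, where
\[
\Lambda_i=\End_{\cO_i}(L_i)\times\End_{\cO_i}(L_i^*).
\]
By Lazard \cite[Chapter V]{Lazard}, the groups $H^j(\cU,L)$ are finitely generated over $\Zp$, and $H^1(\cU,\frakg)$ embeds in $H^1(\frakg\oplus\Qp,\frakg)=0$. Hence some $p^{c_2}$ kills $H^1(\cU,L/p^j)$ for every $j$. Put $c=c_1+c_2$.

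For each $i$, choose a small $t_i\neq0$ with $(\exp(t_iH_i),\exp(t_i))\in\cU$. We use the conditions (A) with parameter $p^ct_i$. Next choose $m$ so large that
\begin{equation}\label{eq:m}
p^{m-c}>\bigl|\cO_i/\Delta_i\cO_i\bigr|\quad\text{for all }i,\qquad\text{where }\Delta_i=p^{2k_ic+1}(2k_i-1)!\,.
\end{equation}
Let $n_0$ be a common threshold for the conditions of Section \ref{sec:local}. These are (U), the conditions attached to the $r_v$, the conditions (I) for $\theta_1,\dots,\theta_r$, and the conditions (A) just specified. Finally, take any $N\geq n_0+m$.

Apply Theorem \ref{thm:finite} to $\Gamma=U/U_N$, $\Pi=P/U_N$ and $\varphi_v=r_v\bmod U_N$. Take $b$ so large that, for $q\equiv1\pmod{p^b}$, Lemma \ref{lem:theta} applies to each $\theta_j$ and $\exp(\log q\cdot H_{\theta_j})\in U_N$. We obtain a surjection
\[
\varphi:G_F\longrightarrow U/U_N .
\]
Impose the conditions attached to $r_v$ on $S$ and the conditions (I) on the sets $Q_j$, suitably conjugated by $P$. Impose (U) elsewhere. Then every $\cD_v$ contains a lift of $\varphi|_{G_v}$. Inertia at the $Q_j$ lies in $\ker\chi$ and normally generates $P/U_N$. Therefore $(\varphi,\chi)$ maps $G_F$ onto $\cU/U_N$.

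Call a prime $q\nmid p$ with condition (U) \emph{auxiliary of type $i$} if, for a suitable choice of $G_q$, we have $\varphi(\sigma_q)=\exp(p^ct_iH_i)$ and $\chi(\sigma_q)$ is so close to $\exp(p^ct_i)$ that $a'\equiv a\pmod{U_N}$ in (A). At such a prime we may replace (U) by (A), and $\cD_q$ still contains a lift of $\varphi|_{G_q}$. In all cases, write $\cL_v$ for the image of $Z_v$ in $H^1(F_v,M)$.

\begin{proposition}\label{prop:kill}
After replacing \textup{(U)} by \textup{(A)} at finitely many auxiliary primes, we have
\[
p^{m-1}H^1_{\cL^\perp}(F,M^*)=0 .
\]
\end{proposition}

The Selmer groups are direct sums over $i$, and a prime of type $i$ affects only the $i$-th summand. For the rest of this section we fix $i$ and drop it from the notation. Thus $M=M_i$, $\cO=\cO_i$, $k=k_i$, and so on. Put $R=\cO/p^m$.

For an auxiliary prime $q$, let $V_q\subset H^1(F_q,M)$ consist of the classes with $f(\tau_q)\in(W\cap L)/p^m$. It contains the unramified classes, and every value of $f(\tau_q)$ in $(W\cap L)/p^m$ occurs. The map
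\[
a_q:V_q\longrightarrow R^k,\qquad f\longmapsto\alpha(f(\sigma_q))
\]
is well defined and surjective. By \eqref{eq:ram}, its kernel is the condition (A).

\begin{lemma}\label{lem:cheb}
Let $\Sigma$ be a finite set of places containing those above $p\infty$ and those where $\varphi$ ramifies. Let $A\subset H^1(G_{F,\Sigma},M)$ be an $R$-submodule, and let $x:A\to R^k$ be $R$-linear. Let $z_1,\dots,z_k\in\bigoplus_{v\in\Sigma}H^1(F_v,M)$. Then there are infinitely many auxiliary primes $q\notin\Sigma$ such that:
\begin{enumerate}
\item $a_q|_A=p^cx$;
\item for $1\leq j\leq k$ there is a global class $f_j$, unramified outside $\Sigma\cup\{q\}$, with $f_j|_\Sigma=p^cz_j$ and $f_j(\tau_q)=e_j$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $B=H^1(G_{F,\Sigma},M^*)$ and $G'=\ker(\varphi,\chi)$. Evaluation of cocycles gives a $G_F$-equivariant homomorphism
\[
G'\longrightarrow Y:=\Hom_R(A,M)\oplus\Hom_R(B,M^*).
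\]
We claim that its image $Y'$ contains $p^cY$. We have $Y'\supset p^{c_1}\Lambda Y'$. The modules $M$ and $M^*$ are free over the self-injective ring $R$. By Morita equivalence and duality, it follows that
\[
\Lambda Y'=\Hom_R(A/A_0,M)\oplus\Hom_R(B/B_0,M^*),
\]
where $A_0$ and $B_0$ consist of the classes vanishing on $G'$. Now $A_0$ embeds in $H^1(\cU,M)$ and so is killed by $p^{c_2}$. Also $B_0=0$ by Lemma \ref{lem:vanish}. This proves the claim.

Choose $\gamma_1\in G_F$ mapping to $(\exp(t_iH_i),\exp(t_i))$ in $\cU/U_N$, and put $\gamma=\gamma_1^{p^c}$. The maps $\alpha$ on $M$ and $\langle e_j,\cdot\rangle$ on $M^*$ are $\gamma_1$-invariant. So for $h\in G'$, $f\in A$ and $\eta\in B$ we have
\[
\alpha(f(h\gamma))=\alpha(f(h))+p^c\alpha(f(\gamma_1)),\qquad
\langle e_j,\eta(h\gamma)\rangle=\langle e_j,\eta(h)\rangle+p^c\langle e_j,\eta(\gamma_1)\rangle .
\]
The maps $\alpha:M\to R^k$ and $M^*\to((W\cap L)/p^m)^*$ are split surjections of $R$-modules, and the $e_j$ are an $R$-basis of $(W\cap L)/p^m$. By the claim, we can therefore choose $h$ so that, for all $f$, $\eta$ and $j$,
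\[
\alpha(f(h\gamma))=p^cx(f),\qquad\langle e_j,\eta(h\gamma)\rangle+\sum_{v\in\Sigma}\langle p^cz_{j,v},\eta\rangle_v=0.
\]
Take $q$ with Frobenius $h\gamma$ in a sufficiently large finite extension. Then $q$ is auxiliary and (1) holds. Assertion (2) follows from \eqref{eq:pairing} and \eqref{eq:PT}.
\end{proof}

\begin{lemma}\label{lem:order}
Impose \textup{(A)} at any finite set of auxiliary primes. If $H^1_{\cL^\perp}(F,M^*)$ has an element of order $p^m$, then so does $H^1_\cL(F,M)$.
\end{lemma}

\begin{proof}
For $j\in\{m-1,m\}$, impose on $M/p^j$ the reductions of the $Z_v$. Let $C_j$ be the group of global \emph{cocycles} satisfying these conditions, and let $C_j^*$ be the dual Selmer group. We have $H^0(F,A^*)=0$ for every subquotient $A$ of $M$, by Lemma \ref{lem:vanish}. Hence \eqref{eq:GW} becomes
\[
|C_j|=p^{j(d+\delta)}|C_j^*|,\qquad\delta=\sum_v(\operatorname{rank}Z_v-d).
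\]
The places above $p$ contribute $d[F:\Q]$ to $\delta$. The other finite places contribute zero, and each archimedean place contributes at least $-d$. So $\delta\geq0$.

Since each $Z_v$ is free, multiplication by $p$ identifies $C_{m-1}$ with $C_m[p^{m-1}]$. On the dual side, $C_{m-1}^*$ injects into $C_m^*[p^{m-1}]$. Therefore
\[
|p^{m-1}C_m|=|C_m|/|C_{m-1}|\geq p^d\,|p^{m-1}C_m^*|>p^d .
\]
Thus $C_m$ maps onto $(\Z/p^m)^{d+1}$. The coboundaries are generated by $d$ elements, so the quotient of $C_m$ by them has an element of order $p^m$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:kill}]
By \eqref{eq:PT} and Lemma \ref{lem:vanish}, the dual of $H^1_{\cL^\perp}(F,M^*)$ is
\[
\cC(\cL)=\operatorname{coker}\Bigl(H^1(F,M)\to\bigoplus_vH^1(F_v,M)/\cL_v\Bigr).
\]
Choose the finite set of auxiliary primes so that $|\cC(\cL)|$ is minimal. Suppose that $\cC(\cL)$ has an element of order $p^m$. Represent it by $z\in\bigoplus_{v\in\Sigma}H^1(F_v,M)$, where $\Sigma$ is finite and contains all places whose condition is not (U). Lemma \ref{lem:order} gives $\xi\in H^1_\cL(F,M)$ of order $p^m$. We shall decrease $|\cC(\cL)|$ by adding two primes. Let $\epsilon_1,\dots,\epsilon_k$ be the standard basis of $R^k$.

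Apply Lemma \ref{lem:cheb} with $A=R\xi$, $x=0$ and $(z_1,\dots,z_k)=(z,0,\dots,0)$. We obtain infinitely many primes $q$, with classes $f_{q,j}$. Choose $2k$ of them, say $q_1,\dots,q_{2k}$, for which the vectors $a_{q_l}(f_{q_l,j})$ do not depend on $l$.

Apply the lemma again, now to $\Sigma\cup\{q_1,\dots,q_{2k}\}$ and the module
\[
A=R\xi\oplus\bigoplus_{l}\bigoplus_{j\geq2}Rf_{q_l,j}.
\]
The values on the $\tau_{q_l}$ show that this sum is direct and that the $f_{q_l,j}$ generate a free summand. The annihilator of $\xi$ is contained in $p^{m-1}R$. So we may define $x$ by $x(\xi)=p\epsilon_1$ and $x(f_{q_l,j})=l\epsilon_j$. Let $z_j$ be zero on $\Sigma$, and unramified at $q_l$ with $a_{q_l}(z_j)=l\epsilon_j$. We obtain a prime $q'$ and classes $f_1',\dots,f_k'$.

Fix $l$ and put $q=q_l$. Let $\cL^+$ be obtained from $\cL$ by imposing $V_q$ and $V_{q'}$, and let $\cL'$ be obtained by imposing (A) at $q$ and $q'$. There is an exact sequence
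\begin{equation}\label{eq:compare}
H^1_{\cL^+}(F,M)\xrightarrow{(a_{q'},\,a_q)}R^{2k}\longrightarrow\cC(\cL')\longrightarrow\cC(\cL^+)\longrightarrow0 .
\end{equation}
The group $\cC(\cL^+)$ is a quotient of $\cC(\cL)$, and the class $f_{q,1}$ shows that $p^cz$ dies in it. Hence $|\cC(\cL^+)|\leq p^{c-m}|\cC(\cL)|$.

The $2k$ classes $\xi,f_{q,2},\dots,f_{q,k},f_1',\dots,f_k'$ lie in $H^1_{\cL^+}(F,M)$. Their images in $R^{2k}$ are the rows of a matrix
\[
\begin{pmatrix}p^{c+1}&0\\ *&p^cl\cdot\mathrm{Id}_{2k-1}+\Omega\end{pmatrix}.
\]
The matrix $\Omega$ is made up of the vectors $a_q(f_{q,j})$ and $a_{q'}(f_j')$, so it does not depend on $l$. Lift it to $\cO$, and put $D(X)=\det(X+\Omega)$. This polynomial is monic of degree $2k-1$, so Lagrange interpolation gives
\[
1=\sum_{l=1}^{2k}\frac{D(p^cl)}{\prod_{l'\neq l}p^c(l-l')}.
\]
Each denominator divides $p^{c(2k-1)}(2k-1)!$. Therefore $D(p^cl)$ divides this number for some $l$. For that $l$, the cokernel of the first map in \eqref{eq:compare} has order at most $|\cO/\Delta\cO|$. By \eqref{eq:m} we get $|\cC(\cL')|<|\cC(\cL)|$, contrary to minimality.
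\end{proof}

\section{Proof of the main theorems}\label{sec:proof}

We keep the notation of Section \ref{sec:aux}, with $M=L/p^m$ again the full module and with the conditions given by Proposition \ref{prop:kill}.

\begin{proposition}\label{prop:limit}
There is a finitely ramified surjection $\rho:G_F\to U$ with $\rho\equiv\varphi\pmod{U_{N+1-m}}$. It maps the normal closure of the inertia groups outside $S$ onto $P$.
\end{proposition}

\begin{proof}
For $n\geq N$ we construct homomorphisms $\varphi_n:G_F\to U/U_n$, with $\varphi_N=\varphi$, such that $\varphi_n|_{G_v}$ lifts to an element of $\cD_v$ for every $v$, and
\begin{equation}\label{eq:window}
\varphi_{n+1}\equiv\varphi_n\pmod{U_{n+1-m}}.
\end{equation}
Since $N+1-m\geq m$, all the $\varphi_n$ give the same action on $M$.

Suppose that $\varphi_n$ is given, with local lifts $s_v\in\cD_v$. By Lemma \ref{lem:vanish}, it lifts to $\varphi':G_F\to U/U_{n+m}$. Write $\varphi'|_{G_v}=\exp(p^nf_v)s_v$ with $f_v\in Z^1(G_v,M)$. Almost all $f_v$ are unramified. By Proposition \ref{prop:kill}, the family $(p^{m-1}f_v)$ is orthogonal to $H^1_{\cL^\perp}(F,M^*)$. So \eqref{eq:PT} gives a global cocycle $f$ with
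\[
z_v:=p^{m-1}f_v-f|_{G_v}\in Z_v\qquad\text{for all }v.
\]
Put $n'=n+1-m$, so that $n'\geq n_0$, and define
\[
\varphi_{n+1}=\exp(-p^{n'}f)\,\varphi'\bmod U_{n+1}.
\]
This is a homomorphism satisfying \eqref{eq:window}. Its restriction to $G_v$ is $\exp(p^{n'}z_v)s_v$ modulo $U_{n'+m}$, which lifts to $\cD_v$ by the definition of a local condition. This completes the induction.

By \eqref{eq:window}, the $\varphi_n$ converge to a homomorphism $\rho$. It is unramified at every prime with condition (U). It agrees with $\varphi$ modulo $U_1$, which lies in the Frattini subgroups of $U$ and of $P$. Both surjectivity assertions therefore follow from the corresponding ones for $\varphi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:hasse}]
Now let $U$ and $P$ be as in the theorem. The image of $P$ in $(\GG/\Gder)(\Qp)$ is generated by torsion elements, so it is finite. Hence $P\cap Z(\GG)$ is finite. Choose an open subgroup $C$ of $U\cap Z(\GG)(\Qp)$ with $C\cap P=1$. The group $U'=U/C$ has Lie algebra $\frakg$, and $P$ is an open normal subgroup of it. As $P$ is a finitely generated pro-$p$ group, finitely many quasi-unipotent elements generate it. Since $\GG$ is isotropic, every simple ideal of $\frakg$ contains a nonzero nilpotent element. So $(U',P)$ is as in Section \ref{sec:prelim}.

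Proposition \ref{prop:limit} gives a surjection $\rho':G_F\to U'$ lifting $\bar\rho\bmod C$. Since
\[
U=U'\times_{U'/P}U/P,
\]
the pair $(\rho',\bar\rho)$ defines a finitely ramified lift $\rho:G_F\to U$ of $\bar\rho$. The inertia groups outside $S$ lie in $\ker\bar\rho$, so $\rho$ maps their normal closure onto $P$. Thus $\rho$ is surjective. For $v\in S$, a $P$-conjugate of $\rho|_{G_v}$ is congruent to $r_v$ modulo $U_{N+1-m}$, and $N$ may be taken arbitrarily large.

For the last assertion, suppose that the completions of $K$ above $v\mid p$ do not contain $\mu_p$. The group $P$ acts trivially on each simple $U$-subquotient $Z$ of $L/p$. Hence $H^0(F_v,Z^*)=0$, and $H^2(F_v,Z)=0$ by local duality. It follows that $H^2(F_v,L/p)=0$, and so $H^2(F_v,\frakg)=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Clearly (2) implies (1). Let $\rho:G_F\to U$ be a surjection and let $v\nmid p$ be finite. The image of inertia at $v$ is generated by $\rho(\tau_v)$, which is conjugate to its own $q_v$-th power. Its eigenvalues in a faithful representation are therefore roots of unity, so it lies in $U^+$. Thus (1) implies (3).

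Assume (3), and let $\bar\rho:G_F\to U/U^+$ be a surjection unramified outside $p$. The Lie algebra of $U^+$ contains all nilpotent elements of $\frakg$. These span an ideal, which is all of $\frakg$ because $\GG$ is isotropic. So $P=U^+$ satisfies the hypotheses of Theorem \ref{thm:hasse}. For $v\mid p$, the maximal pro-$p$ quotient of $G_v$ is free, since $\mu_p\not\subset F_v$ \cite[Theorem 7.5.11]{NSW}. Hence $\bar\rho|_{G_v}$ lifts to $U$. The completions of $K$ above $v$ are pro-$p$ extensions of $F_v$, so they do not contain $\mu_p$. At the archimedean places $\bar\rho$ is trivial. Theorem \ref{thm:hasse} now gives (2).

Finally, the maximal pro-$p$ extension of $\Q$ unramified outside $p$ has Galois group $\Zp$, by the Kronecker--Weber theorem and Burnside's basis theorem. This gives the criterion for $F=\Q$.
\end{proof}

\begin{remark}
The criterion is a real restriction even for split groups. Embed $\mathbb F_{p^2}$ in $M_2(\Fp)$, and put
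\[
U=\{1+pX\in\GL_2(\Zp):\ X\bmod p\in\mathbb F_{p^2}\}.
\]
A quasi-unipotent element $1+pX$ is unipotent, so $X\bmod p$ is nilpotent and hence zero. Thus $U/U^+$ maps onto $(\Z/p)^2$. The group $U$ is therefore not a Galois group over $\Q$, although all its finite quotients are. By contrast, the two principal congruence subgroups between which it lies are both Galois groups over $\Q$.

For $F=\Q$ and $p>\dim\GG+1$, Theorem \ref{thm:main} holds for \emph{every} connected reductive $\GG$. Indeed, an anisotropic factor of the adjoint group then has no nontrivial unipotent elements and no elements of order $p$. So $U/U^+$ maps onto an open subgroup of that factor and is not procyclic. All three conditions fail, since the proof that (1) implies (3) did not use isotropy.
\end{remark}

It remains to deduce the applications stated in the introduction.

\begin{proof}[Proof of Corollary \ref{cor:main}]
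(1) Let $\GG$ be split and simply connected, with root subgroups $u_\beta$. The $k$-th congruence subgroup $U$ is uniform, with Frattini quotient $\Lie(\GG)\otimes\Fp$. This space is spanned by the root vectors $X_\beta$ and the elements
\[
\Ad(u_\beta(1))X_{-\beta}=X_{-\beta}+H_\beta-X_\beta,
\]
because the coroots generate the cocharacter lattice. These vectors are the leading terms of $\GG(\Zp)$-conjugates of the unipotent elements $u_\beta(p^k)$. Hence $U=U^+$. For $\GL_n$ it follows that $U^+=U\cap\SL_n(\Zp)$, so that $U/U^+\simeq1+p^k\Zp$ is procyclic. Now apply Theorem \ref{thm:main}.

(2) The pro-$p$ Iwahori subgroup $P$ is generated by the first congruence subgroup and by unipotent elements. So $P=P^+$, and Theorem \ref{thm:main} applies. The Iwahori subgroup is a semidirect product of $P$ and a finite abelian group. Realize the latter by an extension of $\Q$ unramified at $p$. The splitting provides local lifts, and Theorem \ref{thm:hasse} applies.

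For the last assertion, take $U=\GG(\Zp)$ and let $P$ be the first congruence subgroup. At each finite place, $\bar\rho$ factors through a group $I\rtimes\widehat\Z$ with $I$ of order prime to $p$. Such a group has $p$-cohomological dimension one, so a local lift exists. A lift exists at $\infty$ because $p$ is odd. The completions of $K$ above $p$ are unramified over $\Qp$ and so do not contain $\mu_p$. Again Theorem \ref{thm:hasse} applies.

(3) An open image has an abelian quotient of $\Zp$-rank $\dim Z(\GG)$. Since $\Q$ has only one $\Zp$-extension, the condition is necessary.

Conversely, suppose that $\dim Z(\GG)\leq1$. Choose an open pro-$p$ subgroup $V$ of $\Gder(\Qp)$ normalized by $\iota$, and put $P=V^+$. Choose an open subgroup $C$ of $Z(\GG)(\Qp)$ which is trivial or isomorphic to $\Zp$, and put $U=\langle\iota\rangle CP$. The cyclotomic $\Zp$-extension, together with an imaginary quadratic field in which $p$ splits, gives a surjection $r:G_\Q\to\langle\iota\rangle C$ sending complex conjugation to $\iota$. Put $\bar\rho=r\bmod P$ and $r_v=r|_{G_v}$. The completions of $K$ above $p$ are pro-$p$ extensions of $\Qp$, so Theorem \ref{thm:hasse} gives a finitely ramified surjection $\rho:G_\Q\to U$. The image of complex conjugation lies in $\iota P$ and has order at most two. As $p$ is odd, it is conjugate to $\iota$, and we conjugate $\rho$ accordingly.
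\end{proof}

\end{document}
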